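# Sharp thresholds for intersections of convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** The proportion of an $\ell_p^n$-ball covered by a dilate of an $\ell_q^n$-ball jumps from 0 to 1 at a critical dilation. We characterize all sequences of pairs of convex bodies with this property: the threshold is sharp if and only if no single direction has non-negligible influence. In particular, it is sharp for every pair with a common irreducible symmetry group, and for every pair after a linear change of one body. In both cases the relative width is $O((\log\log n)^2/\log n)$, which is optimal up to the factor $(\log\log n)^2$. These results follow from a dimension-free structure theorem: under any log-concave measure, every norm is $\varepsilon$-close to a convex function of $\exp(O(\varepsilon^{-1}\log^2(1/\varepsilon)))$ linear functionals.

## 1. Introduction

Let $K,L\subset\mathbb R^n$ be convex bodies, where $K$ has barycenter $0$ and $0\in\operatorname{int}L$. Let $X$ be uniform on $K$ and let $\|\cdot\|_L$ be the gauge of $L$. Then
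$$V(t):=\frac{\operatorname{vol}(K\cap tL)}{\operatorname{vol}(K)}=\mathbb P(\|X\|_L\le t).$$
A sequence of such pairs has a *sharp threshold* if there are $t_k>0$ such that $V_k((1-a)t_k)\to0$ and $V_k((1+a)t_k)\to1$ for every $a\in(0,1)$. Put $m=\mathbb E\|X\|_L$. We measure the relative width of the transition by
$$W(K,L)=\int_0^\infty\big|V(mt)-1_{\{t\ge1\}}\big|\,dt=\frac1m\,\mathbb E\big|\|X\|_L-m\big|.$$

### Previous results

Following work of Schechtman and Zinn on a question of V. Milman, Schechtman and Schmuckenschläger [SS] proved that pairs of $\ell_p^n$-balls have a sharp threshold. Juhos and Prochno [JP] extended this to $p$-ellipsoids under a spectral flatness condition. There are analogous theorems for Orlicz balls [KP], matrix balls [KPT], mixed-norm balls [JKP] and Lorentz balls [KPS, MP]. Each proof uses a description of the uniform measure that is special to the family. The authors of [JKP] suspected a universal behaviour among symmetric convex bodies.

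General results were known when one of the bodies is Euclidean. For $L=B_2^n$ and isotropic $K$, sharpness is Klartag's thin-shell theorem [K1]. For Gaussian $X$, which corresponds to $K=B_2^n$, Paouris and Valettas [PV] showed that every norm has a position with width $O(1/\log n)$; see also Tikhomirov [T]. Again for Gaussian $X$, De, Nadimpalli, O'Donnell and Servedio [DNOS] approximated every norm by a maximum of boundedly many affine functions. Nadimpalli [N] reduced their doubly exponential bound to a singly exponential one.

For general pairs, the recently proved Kannan–Lovász–Simonovits (KLS) conjecture (see [BKL]) gives $\operatorname{Var}f(X)\le C\,\mathbb E|\nabla f(X)|^2$ for isotropic $X$. This yields a sharp threshold when the whole gradient of $f=\|\cdot\|_L$ is small compared with $m$. That condition fails already when $K$ and $L$ are both the cube.

### New results

Apply one linear map to both bodies so that $X$ is isotropic, that is, has identity covariance. With $f=\|\cdot\|_L$, define the *maximal influence*
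$$\operatorname{Inf}(K,L)=\frac1m\max_{|\theta|=1}\big(\mathbb E\langle\nabla f(X),\theta\rangle^2\big)^{1/2}.$$
For $u\ge3$ write $\rho(u)=(\log\log u)^2/\log u$. Throughout, $c,C,C_0$ are positive absolute constants.

**Theorem A (characterization).**

1. *If $\operatorname{Inf}(K,L)\le1/u$ with $u\ge3$, then $W(K,L)\le C\rho(u)$.*
2. *For every $\delta>0$ there is $w_\delta>0$, independent of $n,K,L$, such that $\operatorname{Inf}(K,L)\ge\delta$ implies $W(K,L)\ge w_\delta$.*

*A sequence of pairs has a sharp threshold if and only if its maximal influences tend to $0$. The threshold is then at $m$.*

**Theorem B (universality).**

1. *Suppose that a group of linear maps preserves both $K$ and $L$, and that all its nonzero invariant subspaces have dimension at least $d\ge3$. Then $W(K,L)\le C\rho(d)$.*
2. *For arbitrary $K,L$ and $n\ge3$, there is $A\in GL_n$ with $W(K,AL)\le C\rho(n)$.*

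Part 1 applies with $d=n$ to any two 1-symmetric bodies, any two orthogonally invariant norms on real matrices, and any two bodies with the symmetries of the regular simplex. Part 2 is a thin-shell theorem for shells of arbitrary shape: almost all the volume of $K$ lies close to the boundary of a linear image of $L$.

Both theorems hold, with the same proofs, for every centered log-concave $X$ with a density. They rest on the following result, which also describes all thresholds that are not sharp. Write $h_T(x)=\max_{t\in T}\langle t,x\rangle$, so that $\|\cdot\|_L=h_{L^\circ}$.

**Theorem C (structure).** *Let $X$ be isotropic and log-concave in $\mathbb R^n$. Let $f=h_T$, where $T\ni0$ is compact and convex, and suppose $\mathbb Ef(X)\le1$. For $0<\varepsilon\le\frac12$ put*
$$\delta=\exp\big(-32\,\varepsilon^{-1}\log^2(1/\varepsilon)\big).$$
*Let $H$ be any subspace such that*
$$\mathbb E\langle\nabla f(X),\theta\rangle^2\le\delta^2\quad\text{for all unit vectors }\theta\perp H.\tag{1}$$
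*Then there are $N\le e^{5/\varepsilon^2}$ vectors $y_j\in H$ and numbers $c_j$ such that*
$$\mathbb E\Big|f(X)-\max_{j\le N}\big(\langle y_j,X\rangle+c_j\big)\Big|\le C\varepsilon .$$
*A subspace satisfying (1) always exists with $\dim H\le C\delta^{-2}$.*

Theorems A, B and C are convex-geometric analogues of the theorems of Kahn–Kalai–Linial [KKL], Friedgut–Kalai [FK] and Friedgut [F], with no product structure assumed. As far as I know, the dimension bound in Theorem C is new even for Gaussian $X$.

Section 7 shows that the width in Theorem B(1) can be of order $1/\log n$, and that $\dim H\ge e^{c/\varepsilon}$ can be necessary. I do not know whether the extra factors $(\log\log n)^2$ and $\log^2(1/\varepsilon)$ can be removed.

### Method

We first show that a maximum of affine functions is close in $L^2$ to a suitably tuned soft maximum. The key device here is the interpolation and resampling argument of Zhang [Z], which we reproduce. The gradient of the soft maximum carries a bounded amount of information about $X$. A hypercontractive diffusion, built from the moment map [CK, K2, Ko], therefore quickly damps its components of small influence while keeping it nearly optimal. This is in the spirit of Chatterjee's link between chaos and superconcentration [Ch]. The KLS theorem is not used.

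## 2. Tools

Let $\mu$ be the law of $X$. We write $\mathbb Eu=\int u\,d\mu$, and $\|u\|_p$ for the $L^p(\mu)$-norm. Relative entropy is denoted by $D(\cdot\|\cdot)$ and mutual information by $\mathsf I(\cdot\,;\cdot)$.

**Linear functionals.** For isotropic log-concave $X$ and $t\ne0$, Borell's lemma [BGVV] gives
$$\mathbb E|\langle t,X\rangle|\ge c|t|,\qquad \mathbb Ee^{c|\langle t,X\rangle|/|t|}\le2.\tag{2}$$
Consequently,
$$\mathbb E\max_{j\le N}|\langle t_j,X\rangle|\le C\log(2N)\max_j|t_j|.\tag{3}$$
If $0,t\in T$, then $\mathbb Eh_T\ge\mathbb E\langle t,X\rangle_+\ge c|t|/2$. Thus
$$\max_{t\in T}|t|\le C_0\,\mathbb Eh_T\qquad\text{whenever }0\in T.\tag{4}$$
For almost every $x$, the gradient $\nabla h_T(x)$ exists and is the unique maximizer of $\langle\cdot,x\rangle$ on $T$.

**Displacement convexity** (McCann; see [AGS, §9.4]). Let $\mu$ be log-concave, and let $\nu_0,\nu_1$ have bounded densities with respect to $\mu$. If $(Y_0,Y_1)$ is their optimal quadratic coupling and $0<\theta<1$, then
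$$D\big(\operatorname{law}((1-\theta)Y_0+\theta Y_1)\,\big\|\,\mu\big)\le(1-\theta)D(\nu_0\|\mu)+\theta D(\nu_1\|\mu).\tag{5}$$

**A substitute for the Ornstein–Uhlenbeck semigroup.** Call $\mu=e^{-U}dx$ *regular* if $U$ is smooth and $\alpha I\le\nabla^2U\le\beta I$ for some $\alpha,\beta>0$.

**Lemma 1.** *If $\mu$ is centered and regular, there is a symmetric Markov semigroup $(P_s)$ on $L^2(\mu)$ such that*
$$P_sx_i=e^{-s}x_i\quad(1\le i\le n),\qquad \|P_su\|_2\le\|u\|_{1+e^{-s}}.$$

*Proof.* This is the moment-map diffusion of [K2]. We construct it directly, to ensure that its metric is complete.

We use Caffarelli's contraction theorem [Ca, CP]: if $\nabla^2U_0\le a_0I$ and $\nabla^2U_1\ge a_1I>0$, the Brenier map from $e^{-U_0}dx$ to $e^{-U_1}dx$ is $\sqrt{a_0/a_1}$-Lipschitz.

Let $\mathcal K$ be the set of functions $\varphi$ with $\varphi(0)=0$, $\nabla\varphi(0)=0$ and $\beta^{-1}I\le\nabla^2\varphi\le\alpha^{-1}I$ in the sense of distributions. It is convex, and compact under locally uniform convergence. For $\varphi\in\mathcal K$, let $\nabla\psi$ be the Brenier map from the probability measure $\nu_\varphi\propto e^{-\varphi}dx$ to $\mu$.

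Caffarelli's theorem, applied to this map and its inverse, shows that $\psi-\psi(0)-\langle\nabla\psi(0),\cdot\rangle$ belongs to $\mathcal K$. The resulting self-map of $\mathcal K$ is continuous, by compactness and uniqueness of Brenier maps. By the Schauder–Tychonoff theorem it has a fixed point $\varphi$. Thus $\nabla\varphi+z$ pushes $\nu_\varphi$ to $\mu$ for some vector $z$. Since $\int\nabla\varphi\,d\nu_\varphi=0$ and $\mu$ is centered, $z=0$. Hence
$$\log\det\nabla^2\varphi=U(\nabla\varphi)-\varphi+\text{const},$$
and $\varphi$ is smooth by Monge–Ampère regularity.

The weighted manifold $(\mathbb R^n,\nabla^2\varphi,\nu_\varphi)$ is complete. Its Laplacian is
$$\mathcal Lu=\operatorname{tr}\big((\nabla^2\varphi)^{-1}\nabla^2u\big)-\langle\nabla U(\nabla\varphi),\nabla u\rangle .$$
Differentiating the Monge–Ampère equation gives $\mathcal L\partial_i\varphi=-\partial_i\varphi$. By completeness $\mathcal L$ is essentially self-adjoint, so the square-integrable functions $\partial_i\varphi$ are eigenfunctions.

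By Kolesnikov [Ko, Theorem 4.3], convexity of $U$ implies that the Bakry–Émery tensor is at least $\frac12\nabla^2\varphi$, which is half the metric. The theorems of Bakry–Émery and Gross [BGL] then give $\|e^{s\mathcal L}\|_{p\to q}\le1$ when $q-1=e^s(p-1)$. Transfer this semigroup to $\mu$ by the diffeomorphism $\nabla\varphi$. ∎

## 3. Soft maxima

In this section $\mu$ is isotropic and log-concave. In a finite maximum of affine functions we may discard those that are maximal with probability zero.

**Proposition 2.** *Let $l_1,\dots,l_k$ be distinct affine functions and $h=\max_il_i$. Suppose that $\pi_i:=\mu(h=l_i)>0$ and $\mathbb E(h-l_i)\le B$ for all $i$, where $B>0$. For every $\tau>0$ there are numbers $b_i\ge-B$ such that the functions*
$$F=\tau\log\sum_i\pi_ie^{(l_i-b_i)/\tau},\qquad p_i=e^{(l_i-b_i-F)/\tau}$$
*satisfy*
$$\mathbb Ep_i=1,\qquad \mathbb EF=\mathbb Eh,\qquad \|h-F\|_2^2\le2B\tau.$$

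Note that $\sum_i\pi_ip_i=1$ pointwise. Since $l_i\le h$ and $b_i\ge-B$, the set $\Omega=\{h-F\le1\}$ satisfies
$$\mu(\Omega^c)\le2B\tau,\qquad p_i\le e^{(B+1)/\tau}\ \text{ on }\Omega.\tag{6}$$

*Proof.* For a probability measure $\nu$ with bounded density with respect to $\mu$, and for $\tau\ge0$, let
$$\Phi_\nu(\tau)=\sup\big\{\mathbb E\,l_J(Y)-\tau\,\mathsf I(J;Y)\big\},\qquad \Delta_\nu(\tau)=\Phi_\nu(0)-\Phi_\nu(\tau).$$
The supremum is over all couplings of $Y\sim\nu$ and a label $J\sim\pi$.

Since $0\le\mathsf I(J;Y)\le\log k$, the function $\Phi_\nu$ is continuous and nonincreasing. Also $\Phi_\nu(0)\le\int h\,d\nu$, with equality for $\nu=\mu$. The independent coupling shows that $\Delta_\mu(\tau)\le B$.

*Step 1: duality.* Fix $\tau>0$, and write $F_b$ for the function $F$ defined by an arbitrary $b\in\mathbb R^k$. The function
$$\Psi_\nu(b)=\int F_b\,d\nu+\sum_i\pi_ib_i$$
is unchanged when the same constant is added to all $b_i$. On the hyperplane $\sum_i\pi_ib_i=0$ it is strictly convex. It is coercive there, because $F_b\ge l_i-b_i+\tau\log\pi_i$ for every $i$. So it has a unique minimizer $b^\nu$ on this hyperplane, and stationarity gives $\int p_i\,d\nu=1$.

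For any probability vector $r$, the Gibbs variational principle gives
$$\sum_ir_i\big(l_i(y)-b_i\big)-\tau D(r\|\pi)\le F_b(y),$$
with equality for $r_i=\pi_ip_i(y)$. At $b=b^\nu$, this choice of the conditional law of $J$ defines an admissible coupling. Therefore
$$\Phi_\nu(\tau)=\min_b\Psi_\nu(b).\tag{7}$$

Define $F$ using $b^\mu$, shifted by a constant so that $\mathbb EF=\mathbb Eh$. Then $\mathbb Ep_i=1$. Jensen's inequality gives $\mathbb E\log p_i\le0$, that is, $-b_i\le\mathbb E(h-l_i)\le B$.

*Step 2: interpolation and resampling, after [Z].* Put $D=D(\nu\|\mu)$. Let $0<\theta<1$, let $\sigma_0,\sigma_1\ge0$, and put $\sigma=(1-\theta)\sigma_0+\theta\sigma_1$. We claim that
$$(1-\theta)\Phi_\mu(\sigma_0)+\theta\Phi_\nu(\sigma_1)\ge(1-\theta)\Phi_\mu(\sigma)+\theta\Phi_\nu(\sigma)-\theta\sigma D.\tag{8}$$

Take couplings $(J,Y_0)$ and $(J,Y_1)$ with $Y_0\sim\mu$ and $Y_1\sim\nu$. Conditionally on $J$, couple $Y_0$ and $Y_1$ as in (5), and set $Z=(1-\theta)Y_0+\theta Y_1$. Average (5) over $J$ and use the chain rule
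$$\sum_i\pi_iD\big(\operatorname{law}(Y\mid J=i)\,\|\,\mu\big)=\mathsf I(J;Y)+D(\operatorname{law}Y\,\|\,\mu).$$
This gives
$$\mathsf I(J;Z)\le\kappa:=(1-\theta)\mathsf I(J;Y_0)+\theta\,\mathsf I(J;Y_1)+\theta D.$$

Draw $J'$ from the conditional law of $J$ given $Z$, independently of everything else given $Z$. Then $(J',Z)$ has the law of $(J,Z)$. By data processing, $\mathsf I(J';Y_0)$ and $\mathsf I(J';Y_1)$ are at most $\kappa$. Since the $l_i$ are affine,
$$(1-\theta)\mathbb El_{J'}(Y_0)+\theta\,\mathbb El_{J'}(Y_1)=\mathbb El_{J'}(Z)=\mathbb El_J(Z)=(1-\theta)\mathbb El_J(Y_0)+\theta\,\mathbb El_J(Y_1).$$
So the left side of (8) is at least this common value minus $\sigma\kappa$. Taking the supremum over the two original couplings proves (8).

For $0<q<1$, apply (8) with $\theta=1/(1+q)$, $\sigma_0=\sigma/q$ and $\sigma_1=q\sigma$:
$$\Phi_\nu(q\sigma)-\Phi_\nu(\sigma)\ge q\big(\Phi_\mu(\sigma)-\Phi_\mu(\sigma/q)\big)-\sigma D.$$
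Summing over $\sigma=q^j\tau$, $j\ge0$, gives
$$\Delta_\nu(\tau)\ge q\Delta_\mu(\tau/q)-\frac{\tau D}{1-q}\ge\Delta_\mu(\tau)-(1-q)B-\frac{\tau D}{1-q}.$$
If $\tau D<B$, optimizing in $q$ yields
$$\Delta_\nu(\tau)\ge\Delta_\mu(\tau)-2\sqrt{B\tau D}.\tag{9}$$

*Step 3: differentiation in $\nu$.* Let $\xi$ be bounded with $\mathbb E\xi=0$, and take $\nu=(1-a\xi)\mu$ with $a\downarrow0$. Then $D=\frac12a^2\|\xi\|_2^2+o(a^2)$. The coercivity in Step 1 is uniform for small $a$, so $b^\nu\to b^\mu$ by uniqueness of the minimizer. By (7),
$$\Phi_\nu(\tau)=\Psi_\mu(b^\nu)-a\,\mathbb E(\xi F_{b^\nu})\ge\Phi_\mu(\tau)-a\,\mathbb E(\xi F)+o(a).$$
Also $\Phi_\nu(0)\le\int h\,d\nu=\Phi_\mu(0)-a\,\mathbb E(\xi h)$. Hence
$$\Delta_\nu(\tau)\le\Delta_\mu(\tau)-a\,\mathbb E\big(\xi(h-F)\big)+o(a).$$
Comparison with (9) gives $\mathbb E(\xi(h-F))\le\sqrt{2B\tau}\,\|\xi\|_2$. Since $\mathbb E(h-F)=0$, this completes the proof. ∎

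**Lemma 3.** *If $f=h_T$, $0\in T$ and $\mathbb Ef\le1$, then $\|f\|_2\le C$.*

*Proof.* By monotone approximation we may assume that $T$ is a polytope. Apply Proposition 2 to the linear functions given by its vertices, with $B=1$ and $\tau$ a large absolute constant. By (2) and (4), $\mathbb Ee^{F/\tau}\le2e^{1/\tau}$, so $\|F_+\|_2\le C$. Now use $0\le f\le F_++|f-F|$. ∎

The next lemma turns a soft maximum back into a maximum of few terms. The sampling is a variant of the Poisson functional representation of Li and El Gamal [LE].

**Lemma 4.** *Let $f,T$ be as in Lemma 3. Let $h$ be the supremum of a nonempty family of affine functions $\langle t,\cdot\rangle-a$ with $t\in T$ and $|a|\le1$. For $0<\varepsilon\le\frac12$ there is a maximum $\tilde h$ of at most $e^{5/\varepsilon^2}$ members of the family, each shifted by a constant, such that $\mathbb E|h-\tilde h|\le C\varepsilon$.*

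*Proof.* By monotone convergence we may assume that the family is finite. Every member $l$ satisfies $\mathbb E(h-l)\le3$ and, by Lemma 3, $\|h-l\|_2\le C$. Apply Proposition 2 with $B=3$ and $\tau=\varepsilon^2$.

Let $N=\lceil e^{4/\tau}/\tau\rceil$, draw independent labels $J_1,\dots,J_N\sim\pi$, and put
$$h_0=\max_{j\le N}\big(l_{J_j}-b_{J_j}-\tau\log j\big)=F+\tau\log M,\qquad M=\max_{j\le N}\frac{p_{J_j}}j.$$

Fix $x\in\Omega$. The random variable $Y=p_{J_1}(x)$ has mean $1$, and $Y\le\tau N$ by (6). Therefore
$$\mathbb P\big(M(x)>1/\tau\big)\le\sum_{j\ge1}\mathbb P(\tau Y>j)\le\tau$$
and
$$\mathbb P\big(M(x)\le\tau\big)\le\exp\Big(-\sum_{j\ge1}\mathbb P(Y>\tau j)\Big)\le e^{1-1/\tau}\le\tau.$$
By Fubini's theorem and (6), some choice of labels gives $|h_0-F|\le\tau\log(1/\tau)\le\varepsilon$ outside a set of $\mu$-measure at most $8\tau$.

Set $\tilde h=\max(h_0,l_1)$. Since $l_1\le h$, we have $|h-\tilde h|\le|h-h_0|$. Since $h_0\le h+3$, we also have $|h-\tilde h|\le3+h-l_1$. Using the second bound and Cauchy–Schwarz on the exceptional set,
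$$\mathbb E|h-\tilde h|\le\|h-F\|_2+\varepsilon+C\sqrt{8\tau}\le C\varepsilon.$$
Finally, $N+1\le e^{5/\tau}$. ∎

## 4. Proof of Theorem C

By (4), the matrix $\Sigma=\mathbb E\,\nabla f\otimes\nabla f$ has trace at most $C_0^2$. The span of its eigenvectors with eigenvalue greater than $\delta^2$ satisfies (1) and has dimension at most $C_0^2\delta^{-2}$. This proves the last assertion.

Now fix any $H$ satisfying (1), and let $Q$ be the orthogonal projection onto $H^\perp$. We may assume that $\varepsilon$ is below a small absolute constant, since otherwise the zero function is a good enough approximation.

**Step 0: approximation.** Replacing $f$ by $f/2$ changes only the constant $C$ and makes the hypotheses strict.

Approximate $T$ from inside by polytopes containing $0$. The support functions converge in $L^1(\mu)$, and their gradients converge boundedly almost everywhere.

Next approximate $\mu$ by the isotropic normalizations of the measures proportional to $e^{-r|x|^2}(\mu*N(0,rI))$. These are regular, and as $r\to0$ they converge to $\mu$ in total variation and in the Kantorovich $L^1$ distance.

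The hypotheses survive both approximations. The function constructed below is $C_0$-Lipschitz, as is $f$, so the conclusion transfers back with an additional error of at most $\varepsilon$. We may thus assume that $\mu$ is regular and that $T$ is a polytope with vertices $t_i$.

**Step 1: softening.** Apply Proposition 2 to $l_i=\langle t_i,\cdot\rangle$, with $B=1$ and $\tau=\varepsilon^8$. Here $\pi$ is the law of $\nabla f(X)$, and
$$\|f-F\|_2\le\sqrt2\,\varepsilon^4,\qquad \nabla F=\sum_i\pi_ip_it_i\in T.$$

**Step 2: the diffusion damps the directions of small influence.** Let $(P_s)$ be the semigroup of Lemma 1, acting coordinatewise on vector fields. Put
$$S=\log(1/\tau),\qquad u=1_\Omega\,Q\nabla F.$$
By (6), $\mathbb E(1_\Omega p_i)^{1+\tau}\le e^2\,\mathbb Ep_i=e^2$. Lemma 1 therefore gives $\|P_S(1_\Omega p_i)\|_2\le e^2$.

For each unit vector $\theta\perp H$, Cauchy–Schwarz and (1) give the pointwise bound
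$$\langle P_Su,\theta\rangle^2=\Big(\sum_i\pi_i\langle t_i,\theta\rangle P_S(1_\Omega p_i)\Big)^2\le\delta^2\sum_i\pi_i\big(P_S(1_\Omega p_i)\big)^2.$$
Taking the supremum over $\theta$ and integrating, we obtain $\|P_Su\|_2\le e^2\delta$.

By the spectral theorem, $s\mapsto\|P_su\|_2$ is log-convex. Our choice of $\delta$ gives $\delta^{\varepsilon/S}=\varepsilon^4$, so
$$\|P_\varepsilon u\|_2\le\|u\|_2^{1-\varepsilon/S}\,\|P_Su\|_2^{\varepsilon/S}\le C\varepsilon^4.$$
Also $\|u-Q\nabla F\|_2\le C_0\sqrt{2\tau}$ by (6). Hence the $T$-valued field $w=P_\varepsilon\nabla F$ satisfies
$$\|Qw\|_2\le C\varepsilon^4.\tag{10}$$

**Step 3: $w$ is still almost a subgradient of $F$.** Let $F^*$ be the Legendre transform of $F$. Since $\mu$ is centered,
$$F^*\ge-F(0)\ge-\mathbb EF\ge-1.$$
Since $\nabla F\in T$, we also have $F^*(\nabla F)=\langle x,\nabla F\rangle-F\le f-F$. Jensen's inequality gives
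$$F^*(w)\le P_\varepsilon\big[F^*(\nabla F)\big]\le P_\varepsilon(f-F).\tag{11}$$

Consider the nonnegative defect $R=F+F^*(w)-\langle x,w\rangle$. By symmetry of $P_\varepsilon$ and Lemma 1, $\mathbb E\langle X,w\rangle=e^{-\varepsilon}\mathbb E\langle X,\nabla F\rangle$. Together with the first inequality in (11), this gives
$$\mathbb ER\le(1-e^{-\varepsilon})\,\mathbb E\langle X,\nabla F\rangle\le\varepsilon\,\mathbb Ef\le\varepsilon.$$

Let
$$T'=\{t\in T:\ F^*(t)\le1,\ |Qt|\le\varepsilon^3\}.$$
By (10), (11) and Chebyshev's inequality, $\mu(w\notin T')\le C\varepsilon^2$. In particular, $T'$ contains some point $t_0$. Define
$$h(x)=\sup_{t\in T'}\big(\langle t,x\rangle-F^*(t)\big)\le F(x).$$
Where $w\in T'$, we have $F-h\le R$. Everywhere, $F-h\le F-\langle t_0,x\rangle+1$, and the right side has $L^2$-norm at most $C$ by Lemma 3. Thus $\mathbb E(F-h)\le C\varepsilon$, and so $\mathbb E|f-h|\le C\varepsilon$.

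**Step 4: sparsify and project.** Since $|F^*|\le1$ on $T'$, Lemma 4 applies to $h$. It gives $\tilde h=\max_{j\le N}(\langle z_j,\cdot\rangle+c_j)$ with $z_j\in T'$, $N\le e^{5/\varepsilon^2}$ and $\mathbb E|h-\tilde h|\le C\varepsilon$.

Replace each $z_j$ by $y_j=z_j-Qz_j\in H$. By (3), this changes $\tilde h$ in $L^1(\mu)$ by at most
$$\mathbb E\max_j|\langle Qz_j,X\rangle|\le C\varepsilon^3\log(2N)\le C\varepsilon .$$
Since $|y_j|\le C_0$, the resulting function is $C_0$-Lipschitz, as required in Step 0. ∎

## 5. Proof of Theorem A

Normalize so that $X$ is isotropic and $f=\|\cdot\|_L=h_T$ has mean $1$.

**Part 1.** We prove the following for every $g=h_S$, where $S\ni0$ is compact and convex, and every $u\ge3$:
$$\mathbb Eg\le1\quad\text{and}\quad\max_{|\theta|=1}\|\langle\nabla g,\theta\rangle\|_2\le\frac1u\quad\Longrightarrow\quad\mathbb E|g-\mathbb Eg|\le C\rho(u).\tag{12}$$
Since $\mathbb E|g-\mathbb Eg|\le2$, we may assume that $u$ is large. Take $\varepsilon=32\rho(u)$. Then $\log(1/\varepsilon)\le\log\log u$, so the number $\delta$ in Theorem C is at least $1/u$. Theorem C therefore applies with $H=\{0\}$ and shows that $g$ is within $C\varepsilon$ of a constant in $L^1$. This proves (12).

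**Part 2.** For nonempty compact convex $S\subset T$, put $e(S)=\mathbb E|h_S-1|$. This is positive because $X$ has a density, and $e(T)=W(K,L)$.

*Claim. If $S'\subset S$ is compact and convex and $\mu(\nabla h_S\in S')\ge p>0$, then $e(S')\le11e(S)/p^2$.*

Put $r=2e(S)/p$ and $G(y)=\mu(h_{S'}\le y)$. We have $h_{S'}=h_S$ with probability at least $p$, while $\mu(|h_S-1|\ge r)\le p/2$. Hence
$$G(1-r)\le G(1+r)-p/2\le(1-p/2)\,G(1+r).$$
The function $G$ is log-concave, because $\mu$ is log-concave and $h_{S'}$ is convex. So $G(1-r-y)\le e^{-py/(4r)}$ for $y\ge0$, and
$$\mathbb E(1-h_{S'})_+\le r+4r/p\le10e(S)/p^2.$$
Since $h_{S'}\le h_S$, we also have $\mathbb E(h_{S'}-1)_+\le e(S)$. This proves the claim.

We shall also use an elementary fact: if $|Y|\le2C_0$ and $\mathbb EY^2\ge\eta^2$, then $\mathbb P(\pm Y\ge\eta/2)\ge c\eta^2$ for one choice of sign.

Suppose $\operatorname{Inf}(K,L)\ge\delta$. For a suitable unit vector $\theta$, the set
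$$S_0=\{t\in T:\langle t,\theta\rangle\ge\delta/2\}$$
contains $\nabla f$ with probability at least $c\delta^2$. By the claim, $e(S_0)\le C\delta^{-4}W(K,L)$.

Fix $0<\eta\le\frac13$ and define $S_0\supset S_1\supset\cdots$ as follows. Let $a_j\in S_j$ and $r_j$ be the center and radius of the smallest Euclidean ball containing $S_j$. If $\|\langle\nabla h_{S_j}-a_j,v\rangle\|_2\le\eta$ for every unit vector $v$, stop. Otherwise, for a suitable unit vector $v$, the set
$$S_{j+1}=\{t\in S_j:\langle t-a_j,v\rangle\ge\eta/2\}$$
contains $\nabla h_{S_j}$ with probability at least $c\eta^2$. Then $e(S_{j+1})\le C\eta^{-4}e(S_j)$.

Every $t\in S_{j+1}$ satisfies $|t-a_j-\eta v/2|^2\le r_j^2-\eta^2/4$. So the process stops after at most $4C_0^2/\eta^2$ steps. Call the final set $S$ and its center $a$. We have $e(S)\le C(\delta,\eta)W(K,L)$, and $|a|\ge\delta/2$ because $a\in S_0$.

The function $g=h_{S-a}=h_S-\langle a,\cdot\rangle$ satisfies the hypotheses of (12) with $u=1/\eta$. By (2),
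$$c\delta\le\mathbb E|\langle a,X\rangle|\le\mathbb E|g-\mathbb Eg|+\mathbb E|h_S-\mathbb Eh_S|\le C\rho(1/\eta)+2C(\delta,\eta)W(K,L).$$
Choose $\eta$, depending only on $\delta$, so that $C\rho(1/\eta)\le c\delta/2$. This proves Part 2.

**The criterion.** It remains to show that a sharp threshold is equivalent to $W\to0$. If $W\to0$, Markov's inequality gives a sharp threshold at $m$.

Conversely, suppose that $\|X_k\|_{L_k}/t_k\to1$ in probability. Lemma 3 and the Paley–Zygmund inequality give $m_k\le Ct_k$ for large $k$. The ratios are therefore bounded in $L^2$ and converge to $1$ in $L^1$. Thus $m_k/t_k\to1$ and $W\to0$. ∎

## 6. Proof of Theorem B

Let $X$ be isotropic and $f=\|\cdot\|_L=h_T$.

**Part 1.** The group preserves the covariance of $X$, so it consists of orthogonal maps. It also preserves $f$, and hence commutes with $\Sigma=\mathbb E\,\nabla f\otimes\nabla f$. The top eigenspace of $\Sigma$ is thus invariant and has dimension at least $d$. By (4), $\operatorname{tr}\Sigma\le C_0^2m^2$. Therefore $\operatorname{Inf}(K,L)\le C_0/\sqrt d$, and Theorem A applies. For bounded $d$, use $W\le2$.

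**Part 2.** As in [PV], the position comes from a topological argument. Choose $r,R>0$ with $rB_2^n\subset T\subset RB_2^n$, and put $\kappa=r^2/n$. For positive definite $A$, let
$$M(A)=\mathbb E\,\nabla f(AX)\otimes\nabla f(AX).$$
Then $0\le M(A)\le R^2I$. The map $M$ is continuous, because the law of $AX$ is continuous in total variation. So $A\mapsto(M(A)+\kappa I)^{-1/2}$ is a continuous self-map of the compact convex set
$$\{A:\ (R^2+\kappa)^{-1/2}I\le A\le\kappa^{-1/2}I\}.$$
By Brouwer's theorem it has a fixed point $A$, which satisfies
$$AM(A)A+\kappa A^2=I.\tag{13}$$

The function $g=f\circ A=h_{AT}$ is the gauge of $A^{-1}L$, and $\mathbb E\,\nabla g\otimes\nabla g=AM(A)A\le I$. Put $m'=\mathbb Eg$. By (4), $\operatorname{tr}(AM(A)A)\le(C_0m')^2$ and $r\|A\|_{\mathrm{op}}\le C_0m'$. Taking traces in (13) gives $n\le2(C_0m')^2$. Hence
$$\operatorname{Inf}(K,A^{-1}L)\le1/m'\le C/\sqrt n,$$
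and Theorem A applies. ∎

## 7. Examples

**Near-optimality.** Let $X$ be standard Gaussian and let $f$ be $\max_i|x_i|$, normalized to have mean $1$. By the classical Gumbel limit, for large $n$ there are $a<b$ with $b-a\ge c/\log n$ and $\mathbb P(f\le a)=\mathbb P(f\ge b)=\frac13$.

A uniform point of $\sqrt nB_2^n$ can be written as $X$ times a random factor $1+O_{\mathbb P}(n^{-1/2})$. Hence $W(B_2^n,B_\infty^n)\ge c/\log n$. So Theorems A(1) and B(1) are optimal up to the squared iterated logarithm.

Next let $\dim H\le n^{1/3}$, let $\Pi$ be the orthogonal projection onto $H$, and suppose $\mathbb E|f(X)-g(\Pi X)|\le\varepsilon$ for some function $g$. We show that $\varepsilon\ge c/\log n$ for large $n$.

The average of $\|\Pi O\Pi\|_{\mathrm{HS}}^2$ over signed permutation matrices $O$ is $(\dim H)^2/n=o(1)$. So for some $O$, the Gaussian pair $(\Pi X,\Pi OX)$ is within $o(1)$ of an independent pair in total variation. Both $g(\Pi X)$ and $g(\Pi OX)$ are within $\varepsilon$ of $f(X)$ in $L^1$.

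Put $\gamma=(b-a)/4$. We may assume $\varepsilon\le\gamma/12$. Then each of the events $\{g(\Pi X)\le a+\gamma\}$ and $\{g(\Pi OX)\ge b-\gamma\}$ has probability at least $\frac14$. Thus
$$2\varepsilon\ge\mathbb E|g(\Pi X)-g(\Pi OX)|\ge\big(\tfrac1{16}-o(1)\big)2\gamma,$$
as required. Hence dimension $e^{c/\varepsilon}$ can be necessary in Theorem C.

**The ellipsoids of [JP].** Fix $1\le q<\infty$. Let $K$ be any isotropic body and $L=\{x:\sum_i|x_i/\sigma_i|^q\le1\}$. After scaling,
$$f(x)=\Big(\sum_ia_i|x_i|^q\Big)^{1/q},\qquad a_i=\frac{\sigma_i^{-q}}{\sum_j\sigma_j^{-q}}.$$
Let $a=\max_ia_i$. By (2), $c\le\mathbb Ef\le Cq$. The function $f$ is $a^{1/\max(q,2)}$-Lipschitz, while $|\partial_if|=a_i(|x_i|/f)^{q-1}\ge c_qa_i$ with probability at least $\frac12$. Hence
$$c_q\,a\le\operatorname{Inf}(K,L)\le Ca^{1/\max(q,2)}.$$
By Theorem A, the threshold is sharp if and only if
$$\frac{\max_i\sigma_i^{-q}}{\sum_j\sigma_j^{-q}}\to0.$$
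The hypothesis of [JP, Theorem A] implies this by the arithmetic–geometric mean inequality. In the convex range, the displayed condition is thus the exact one, and it applies to every isotropic body in place of the $\ell_p^n$-ball.
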